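# Cycles of random band permutations: the $W^2$ localization length and a universal scaling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choose a permutation of $\{1,\dots,n\}$ uniformly among those with $|\pi(i)-i|\le W$, or more generally with probability proportional to $\prod_i f((\pi(i)-i)/W)$, where $f$ is even and log-concave. We prove the conjecture that its cycles have size $\min(W^2,n)$, with exponential localization on scale $W^2$. The best previous general bound was $W^3$. We also find the scaling limit of the cycles, which depends on $f$ only through its variance.

## 1. Introduction

Let $f:\mathbb R\to[0,1]$ be even and log-concave, with $f(0)=1$ and $0<\int f<\infty$. For $W\ge1$, consider the random permutation of $[n]$ with
$$P(\pi)\propto w(\pi)=\prod_{i=1}^nF(\pi(i)-i),\qquad F(d)=f(d/W).$$
The main examples are $f_p(x)=e^{-|x|^p}$ for $1\le p<\infty$, and $f_\infty=\mathbf 1_{[-1,1]}$, which gives the uniform band permutation. Let $\mathcal C(x)$ be the cycle containing $x$. Constants $c,C>0$ depend only on $f$ unless stated otherwise.

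### Previous results

In analogy with random band matrices, cycles are conjectured to have size $\min(W^2,n)$. The conjecture is due to Fyodorov and Muirhead [6], and is stated for all $p\in[1,\infty]$ by Drogin and Hernández [3].

- Zhong [10] proved it for $p=1$, along with a Poisson–Dirichlet limit when $n\ll W^2$. Gladkich and Peled [7] had proved the analogous results for the Mallows measure $q^{\mathrm{inv}(\pi)}$. Both proofs use sampling algorithms special to the model.
- For all $p$, Drogin and Hernández [3] proved $P(\operatorname{diam}\mathcal C(x)\ge L)\le2e^{-cL/W^3}$.
- Elboim and Peled [4] found limit laws for an exactly solvable variant with randomly placed sites, and raised the question of universality.

To my knowledge, the conjecture was open for every $p>1$. No limit law was known in the critical or localized regime for any $p$, including $p=1$.

### New results

**Theorem 1.** For all $n,W\ge1$, $x\in[n]$ and $L\ge0$,
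$$P(\operatorname{diam}\mathcal C(x)\ge L)\le Ce^{-cL/W^2}.$$

To describe the scaling limit, put
$$\sigma^2=\frac{\int x^2f}{\int f},\qquad \xi=\frac{\sigma^2W^2}{2}.$$
Given *tagged points* $x_1<\dots<x_k$, follow the orbit of $x_i$ until it next meets a tagged point $x_j$. Set $\hat\pi(i)=j$, and let $M_i$ be the largest site on this path, endpoints included.

Given real numbers $s_1,\dots,s_k$, put $T_{ij}=\max(s_i,s_j)+E_{ij}$, where the $E_{ij}$ are independent standard exponentials. Scan the pairs $(i,j)$ in increasing order of $T_{ij}$. Set $\tau(i)=j$ whenever $i$ has no image yet and $j$ has no preimage yet. This defines a random permutation $\tau$ of $[k]$.

**Theorem 2.** Fix $k$ and let $n,W\to\infty$. Suppose $(x_i-x_1)/\xi\to s_i<\infty$ and $(n-x_1)/\xi\to\ell\in[0,\infty]$. Then
$$\Big(\hat\pi,\ \big((M_i-x_1)/\xi\big)_{i\le k}\Big)\ \Longrightarrow\ \Big(\tau,\ \big(\min(T_{i\tau(i)},\ell)\big)_{i\le k}\Big).$$

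**Corollary 3.**

(a) For all $n,W\ge1$ and $x\in[n]$,
$$c\min(W^2,n)\le E|\mathcal C(x)|\le1+E\operatorname{diam}\mathcal C(x)\le C\min(W^2,n).$$

In the remaining parts, $n,W\to\infty$.

(b) If $n/W^2\to0$, the ranked cycle lengths divided by $n$ converge to the Poisson–Dirichlet law $\mathrm{PD}(1)$.

(c) If $n/\xi\to\ell\in(0,\infty)$, they converge to a law that depends only on $\ell$. Two uniform points lie on the same cycle with probability tending to $(\ell-1+e^{-\ell})/\ell^2$.

(d) If $\min(x,n-x)/W^2\to\infty$, then $(\max\mathcal C(x)-x)/\xi$ converges to a standard exponential. Moreover $|\mathcal C(x)|/\xi$ converges, with all moments, to a variable $\mathcal L$ satisfying
$$Ee^{z\mathcal L}=1+\left(\frac{J_1(2\sqrt z)}{J_0(2\sqrt z)}\right)^2$$
for small $|z|$, where $J_0,J_1$ are Bessel functions.

In case (d), $E|\mathcal C(x)|\sim\xi$, which equals $W^2/6$ for the uniform band permutation. Since $E\mathcal L=1$ and $E\mathcal L^2=2$, the limit is not a multiple of the Gamma$(1/2)$ law found in [4].

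### Method

We use Elizalde's cycle diagrams [5], a pictorial form of the Foata–Zeilberger and Biane bijections with weighted Motzkin paths. A permutation is built by sweeping from left to right. The open rays are joined in pairs, and a cycle is completed exactly when a down step closes a joined pair. A similar exposure appears in [7].

Our weights do not factor along this sweep, so we adapt the idea in two ways. For Theorem 1, we measure the extent of a cycle in up steps of the Motzkin path, and show that any up step can be turned into a down step that closes the cycle. For Theorem 2, we condition on most of the diagram so that the remaining choices are exactly uniform, and then sweep through those choices.

The limit process is Kingman's coalescent with killing. This is consistent with the appearance of Fleming–Viot processes in Brownian loop soups conditioned on their occupation field [1], although we do not use that connection.

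## 2. Switchings and the Motzkin path

The function $f$ is nonincreasing on $[0,\infty)$. It satisfies $f(s)\le Ce^{-c|s|}$, and $f(s+t)\le f(s)f(t)$ for $s,t\ge0$. It is continuous except possibly at $\pm R$, where $R=\sup\{s:f(s)>0\}\in(0,\infty]$. Fix $\delta\in(0,R)$. The measure $P$ is invariant under inversion of $\pi$ and under reflection of $[n]$.

We regard $\pi$ as its set of edges $i\to\pi(i)$, each with a source and a target. A *swap* replaces $i\to y$, $j\to z$ by $i\to z$, $j\to y$. We use three facts.

**(S1)** If $i<j$ and $z<y$, the swap does not decrease $w$. This is log-concavity.

**(S2)** If $g=\min(j,y)-\max(i,z)>0$, then
$$F(y-i)F(z-j)\le F(g)^2F(z-i)F(y-j).$$
Indeed, with $\alpha=|z-i|$ and $\beta=|y-j|$, the two old lengths are $\{g+\alpha,g+\beta\}$ or $\{g,g+\alpha+\beta\}$.

**(S3)** Each site is the left endpoint of at most two edges. Hence, with $D=\int f^2$,
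$$\sum_{e:\ \min e>t}F(\min e-t)^2\le2\sum_{g\ge1}F(g)^2\le DW.$$
The mirror statement also holds.

All switching arguments below are the same double count. Given a measure $Q$ and a family of moves $\pi\to\pi'$ within its support, the expected number of moves out of $\pi$ equals the expected *reverse weight*. The reverse weight of $\pi'$ is the sum of $Q(\pi)/Q(\pi')$ over all moves into $\pi'$.

A site $t$ is an *opener* if $\pi(t),\pi^{-1}(t)>t$, and a *closer* if both are less than $t$. Otherwise it is a fixed point or a *bounce*. The Motzkin path of the cycle diagram has height
$$\kappa_t=\#\{i:i\le t<\pi(i)\}=\#\{i:\pi(i)\le t<i\}.$$
It rises at openers, falls at closers, and is level elsewhere.

Let $U_I$ be the number of openers in an interval $I$. For $\theta\in[0,1]$, let $Q(\pi)\propto w(\pi)e^{-\theta U_I}$. A swap changes $U_I$ by at most $4$.

**Lemma 4.** Uniformly in $\theta,I,t$, we have $E_Q\kappa_t^2\le CW^2$, and $Q(\kappa_t=h)\le e^{-h}$ for $h\ge C_0W$.

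*Proof.* Swap an edge crossing the cut after $t$ rightwards with one crossing it leftwards. This lowers $\kappa_t$ by one. At most $4g$ pairs of edges lie on opposite sides of the cut with gap $g$. By (S2),
$$h^2Q(\kappa_t=h)\le e^4\sum_{g\ge1}4gF(g)^2\,Q(\kappa_t=h-1)\le CW^2Q(\kappa_t=h-1).$$
Thus $Q(\kappa_t=h)\le(CW^2)^h/h!^2$, which gives both claims. ∎

**Lemma 5.** There is $C_1$ such that $Ee^{-U_I}\le e^{-c|I|}$ whenever $W\ge C_1$ and $I\subset[n]$ is an interval with $|I|\ge C_1W$.

*Proof.* Since $-\frac{d}{d\theta}\log Ee^{-\theta U_I}=E_QU_I$, it suffices to prove $E_QU_I\ge c|I|$ for all $\theta\in[0,1]$.

Let $m=\lfloor\delta W/2\rfloor$. For $m\le t\le n-m$, let $A$ be the event that $\kappa_{t-m},\kappa_t,\kappa_{t+m}\le\varepsilon m$. On $A$, each of $(t-m,t]$ and $(t,t+m]$ contains at least $(1-2\varepsilon)m$ edges. Swapping one edge from each interval multiplies $Q$ by at least $e^{-4}f(\delta)^2$, and both new edges cross the cut. Therefore
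$$(1-2\varepsilon)^2m^2Q(A)\le C(\varepsilon m+1)^2.$$
For small fixed $\varepsilon$ and large $W$, this gives $Q(A)\le1/2$. Summing over $t$,
$$\sum_{t\in I}E_Q\kappa_t\ge cW|I|.\tag{1}$$

We now bound the same sum from above, according to the type of $t$.

- *Fixed points.* Swap $t\to t$ with one of the $\kappa_t$ edges passing over $t$ rightwards. By (S1), $w$ does not decrease, and the move can be undone in only one way. So $E_Q[\kappa_t;\ t\text{ fixed}]\le e^4$.
- *Bounces.* Suppose $i\to t\to y$ with $i<t<y$. Swap $i\to t$ with one of the $\kappa_t$ edges $j\to z$ with $z<t<j$. Then $t$ becomes an opener. The reverse move is determined by the edge $i\to z$, so the reverse weight is at most $e^4DW$ by (S2) and (S3). Inversion handles the other bounces. Hence $E_Q[\kappa_t;\ t\text{ bounce}]\le CW\,Q(t\text{ opener})$.
- *Openers and closers.* The interval $I$ contains at most $U_I+\kappa_{\min I-1}$ closers. Apply Cauchy–Schwarz and Lemma 4.

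Together with (1), these bounds give
$$cW|I|\le e^4|I|+CW\,E_QU_I+CW\sqrt{|I|(E_QU_I+W)}.$$
The claim follows when $C_1$ is large. ∎

## 3. Sharp localization

Let $M=\max\mathcal C(x)$. Let $N$ be the number of openers of $\pi$, on any cycle, in the interval $(x,M)$.

**Lemma 6.** For $j\ge1$, $P(N\ge j)\le(DW)^2P(N=j-1)$.

*Proof.* Suppose $N\ge j$, and let $t<M$ be the $j$th opener to the right of $x$. Its edges are $a\to t\to b$, with $a,b>t$. Let $v\to\dots\to x\to\dots\to u$ be the maximal path through $x$ inside $[1,t-1]$. Its neighbouring edges are $z\to v$ and $u\to y$. Since $t$ is an opener, $y,z>t$. Replace the four distinct edges
$$u\to y,\quad a\to t,\quad t\to b,\quad z\to v$$
by
$$u\to t,\quad a\to y,\quad t\to v,\quad z\to b.$$
In the resulting permutation $\pi'$, the site $t$ is a closer and is the maximum of the cycle of $x$. Sites left of $t$ keep their types, so $N(\pi')=j-1$. Two applications of (S2) give
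$$w(\pi)\le F(\min(a,y)-t)^2F(\min(z,b)-t)^2\,w(\pi').$$
The permutation $\pi'$ determines $t,u,v$. So $\pi$ is determined by $\pi'$ and the two edges $a\to y$, $z\to b$. By (S3), the reverse weight is at most $(DW)^2$. ∎

*Proof of Theorem 1.* Lemma 6 gives $P(N\ge j)\le(1+(DW)^{-2})^{-j}$. Let $W\ge C_1$, and let $L\ge C_1W$ be an integer. If $M>x+L$, then $I=(x,x+L]\subset[n]$ and $N\ge U_I$. With $c$ from Lemma 5,
$$P(M>x+L)\le P(N\ge cL/2)+P(U_I<cL/2)\le2e^{-c'L/W^2}.$$
Smaller $L$ are covered by enlarging the prefactor.

For $W<C_1$, the argument of [3] suffices; we recall it for general $f$. If $x\le t<M$, swap the two edges that enter and leave the maximal path through $x$ in $[1,t]$. Counting as in Lemma 4 gives
$$P(M>t)\le C\,E[e^{-c(t-M)};\,M\le t].$$
Multiply by $e^{\theta(t-x)}$ and sum over $t\ge x$. For small $\theta$ this yields $Ee^{\theta(M-x)}-1\le C\theta\,Ee^{\theta(M-x)}$. Hence $Ee^{\theta(M-x)}\le2$ for a constant $\theta>0$.

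Reflection gives the same bounds for $x-\min\mathcal C(x)$. ∎

## 4. The local law

From now on we work along sequences with $W\to\infty$. A set $H$ of edges, depending on $W$, is *light* if
$$|H|+\log(1/P(H\subset\pi))=o(W).$$
Write $P_H=P(\,\cdot\mid H\subset\pi)$. Under $P_H$ we swap only edges outside $H$. Lemma 4 gives
$$E_H[\kappa_t^2;\ \kappa_t>C_0W]\le e^{-cW}.\tag{2}$$

**Lemma 7.** Let $H$ be light, $X\subset[1,s]$ and $r\ge0$. The $P_H$-expected number of edges outside $H$ from $X$ to $(s+rW,n]$ is at most $Ce^{-cr}\min(|X|,W)+e^{-cW}$. The reflected and inverted statements also hold.

*Proof.* For $t\ge s$, let $Y_t$ count the edges outside $H$ from $X$ to $(t,n]$. Suppose $t'=t+\lceil5C_0W\rceil\le n$, and let $A=\{\kappa_t,\kappa_{t'}\le C_0W\}$. On $A$, at least $2C_0W$ edges outside $H$ lie inside $(t,t']$. Swap one of them with an edge counted by $Y_{t'}$.

By (S1), $w$ does not decrease. One new edge is counted by $Y_t$. The other crosses the cut after $t'$, whose height is unchanged. Hence $2C_0W\,E_H[Y_{t'};A]\le C_0W\,E_HY_t$. By (2), $E_HY_{t'}\le\frac12E_HY_t+e^{-cW}$. Now iterate, starting from $Y_s\le\min(|X|,\kappa_s)$. ∎

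Take $x_0\in[n]$ such that $([1,n]-x_0)/W$ converges to a closed interval $\Lambda\subset\mathbb R$ of positive, possibly infinite, length. Put
$$\mu_W=\frac1W\sum_i\delta_{((i-x_0)/W,\ (\pi(i)-x_0)/W)}.$$

**Proposition 8.** For light $H$, the measure $\mu_W$ converges vaguely, in $P_H$-probability, to the measure with density
$$q_\Lambda(x,y)=a(x)f(y-x)a(y).$$
Here $a$ is the unique function that vanishes off $\Lambda$, is positive on $\Lambda$, and satisfies $a\cdot(f*a)=1$ there. On $\Lambda$ it is uniformly continuous, and it is bounded above and below by positive constants depending only on $f$ and $\min(|\Lambda|,1)$. In particular, $q_{\mathbb R}(x,y)=f(y-x)/\int f$.

For bounded $\Lambda$, positive $f$ and $H=\emptyset$, such a limit is due to Mukherjee [8].

*Proof.* The measures $\mu_W$ are locally uniformly bounded. Let $\mu$ be a subsequential limit in law. All statements about $\mu$ below hold almost surely.

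**Step 1: relations satisfied by $\mu$.** By Lemma 7, no mass escapes along long edges. So both marginals of $\mu$ are Lebesgue measure on $\Lambda$, and by (2),
$$\kappa(t):=\mu\{x<t<y\}=\mu\{y<t<x\}\le C_0.\tag{3}$$
This holds first for rational $t$, and then for all $t$ by continuity.

Let $*$ be the map $(x,y,x',y')\mapsto(x,y',x',y)$. For $\varphi\in C_c(\mathbb R^4)$, put
$$Z_{ij}=W^{-2}(\varphi-\varphi\circ*)\,F(\pi(j)-i)F(\pi(i)-j),$$
where $\varphi-\varphi\circ*$ is evaluated at the rescaled quadruple $(i,\pi(i),j,\pi(j))$. Let $Z=\sum Z_{ij}$, summed over $i\ne j$ that are not sources of edges of $H$.

Let $\pi^{ij}$ be the result of swapping the edges with sources $i,j$. Then $w(\pi)Z_{ij}(\pi)=-w(\pi^{ij})Z_{ij}(\pi^{ij})$. As in Chatterjee's method of exchangeable pairs [2],
$$E_HZ^2=\tfrac12\sum_{i,j}E_H\big[Z_{ij}(\pi)(Z(\pi)-Z(\pi^{ij}))\big]=O(1/W),$$
because $\sum|Z_{ij}|=O(1)$ and a swap changes $Z$ by $O(1/W)$.

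Let $f_-$ and $f_+$ be the lower and upper semicontinuous versions of $f$, and set
$$m_\pm=f_\pm(y'-x)f_\pm(y-x')\,\mu(dx,dy)\,\mu(dx',dy').$$
Passing to the limit for a countable dense family of $\varphi\ge0$ gives
$$m_-(A)\le m_+(*A)\quad\text{for all Borel }A\subset\mathbb R^4.\tag{4}$$

Let $B=\{|x-y|<R\}$ and $S=\operatorname{supp}\mu$. Inequality (4) has two consequences.

(i) If $(x,y),(x',y')\in S$ and $(x,y'),(x',y)\in B$, then $(x,y'),(x',y)\in S$.

(ii) On each open square $I\times I\subset B$, the measure $\tilde\mu=\mu/f(y-x)$ is a product measure. Indeed, $m_-=m_+$ on $I^4$, so (4) makes $\tilde\mu\otimes\tilde\mu$ invariant under $*$ there.

**Step 2: $\mu$ has a density $q(x,y)=a(x)f(y-x)b(y)$.** If $R=\infty$, this follows from (ii) and the marginals. Suppose $R<\infty$, and let $t$ be an interior point of $\Lambda$. We first show that $(t,t)\in S$.

Since $S\subset\overline B$, its projections are closed, so there are points $(x,t),(t,y)\in S$. We are done if $x=t$ or $y=t$. By (i), we are also done if $x$ and $y$ lie on the same side of $t$.

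If $\kappa(t)=0$, the restriction of $\mu$ to $(t,\infty)^2$ has Lebesgue marginals on $\Lambda\cap(t,\infty)$, so we can choose $x,y\ge t$. If $\kappa(t)>0$ and $x<t<y$, then (3) provides $(x',y')\in S$ with $y'<t<x'$. By (i), $(t,y')\in S$, and we replace $y$ by $y'$. The case $y<t<x$ is symmetric.

Now take an open interval $I\subset\Lambda$ of length at most $R$. The two factors in (ii) have full support, because $S$ contains the diagonal. They are absolutely continuous, because the marginals of $\mu$ are. Thus $\mu|_B$ is absolutely continuous, and every such square has positive mass.

Suppose the line $y=x+R$ carried mass. Then the set $A=\{y=x+R,\ x',y'\in(x,y)\}$ would have $m_-(A)>0$. But $*A$ is a Lebesgue-null subset of $B\times B$, contradicting (4). The other boundary line is treated in the same way.

On each square and each of its diagonal subsquares, the factors $(a,b)$ are unique up to $(a,b)\mapsto(ca,b/c)$. They can therefore be continued along $\Lambda$ to give a global factorization. The marginals force $a,b>0$ almost everywhere on $\Lambda$.

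**Step 3: $a/b$ is constant.** Put $u=a/(a+b)$ on $\Lambda$, and $u=0$ elsewhere. Then
$$j(x,y):=q(x,y)-q(y,x)=f(y-x)\,(a+b)(x)\,(a+b)(y)\,(u(x)-u(y)).$$
Consequently
$$\mathcal E(x):=\int j(x,y)(u(x)-u(y))\,dy\ \ge\ \int(q(x,y)+q(y,x))(u(x)-u(y))^2\,dy.\tag{5}$$
Define
$$\Phi(t)=\iint_{x<t<y}j(x,y)(u(x)+u(y))\,dx\,dy.$$
Since $j$ is antisymmetric and $\int j(x,y)\,dy=0$, we have $\Phi(s)-\Phi(t)=\int_s^t\mathcal E$. Also $|\Phi|\le2\kappa\le2C_0$. Hence $\mathcal E$ is integrable.

By (3),
$$\kappa(t)\Phi(t)=\int_{x,y'<t<x',y}q(x,y)q(x',y')\big[(u(x)-u(y'))+(u(y)-u(x'))\big].$$
On this domain, (S2) gives
$$q(x,y)q(x',y')\le f(t-\max(x,y'))\,q(x,y')\cdot f(\min(x',y)-t)\,q(x',y).$$
Each of the two factors on the right has integral at most $\int f$. By (5) and Cauchy–Schwarz,
$$\int(q(v,y)+q(y,v))\,|u(v)-u(y)|\,dy\le\sqrt{2\mathcal E(v)}.$$
It follows that
$$\Phi(t)^2\le2\kappa(t)|\Phi(t)|\le C\,(f*\sqrt{\mathcal E})(t).$$
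The right side is a convolution of two $L^2$ functions, so it vanishes at $\pm\infty$. Hence $\int\mathcal E=0$, and (5) shows that $u$ is constant on $\Lambda$. We may normalize so that $a=b$. Then $a\cdot(f*a)=1$ on $\Lambda$.

**Step 4: bounds and uniqueness.** Any positive solution satisfies $f(\delta)(\int_Ia)^2\le\delta$ for intervals $I$ of length $\delta$. So $f*a\le C$, and thus $a\ge c$ on $\Lambda$. This in turn gives $f*a\ge c$ and $a\le C$ on $\Lambda$. Therefore $a=1/(f*a)$ is uniformly continuous on $\Lambda$.

If $a'$ is another solution, then $h=a'/a$ satisfies $h(x)\int q(x,y)h(y)\,dy=1$. Hence $\sup h\cdot\inf h=1$. Choose $x_i$ with $h(x_i)\to\sup h$. Then
$$\int q(x_i,y)(h(y)-\inf h)\,dy\to0.$$
Since $h$ is uniformly continuous and $q\ge c$ near the diagonal, $\sup h=\inf h=1$. ∎

**Proposition 9.** In the same setting, suppose that $x_0$ is not the source of an edge of $H$, and let $\Sigma\subset[n]$ have size $o(W)$. Fix $m$. Under $P_H$, the sequence $((\pi^i(x_0)-x_0)/W)_{0\le i\le m}$ converges to the Markov chain with kernel $q_\Lambda$ started at $0$. With probability tending to one, $\pi(x_0),\dots,\pi^m(x_0)$ avoid $\Sigma$.

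*Proof.* Take $m=1$ first. By Lemma 7, $Y=(\pi(x_0)-x_0)/W$ is tight. Fix a finite $r\le R$, and $\varepsilon>0$ with $r/2+\varepsilon<R$.

Let $A$ be the following event: for every site $y$ with $|y-x_0|\le rW$, at least $c_rW$ edges outside $H$ have both ends within $\varepsilon W$ of $(x_0+y)/2$. By Proposition 8, $P_H(A)\to1$ for a suitable $c_r>0$. Swapping $x_0\to y$ with one of these edges multiplies $w$ by at least $f(r/2+\varepsilon)^2$. Given $y$, the swap can be undone in only one way. Thus
$$P_H(\pi(x_0)=y,\ A)\le C_r/W.$$
So $\Sigma$ is avoided with probability tending to one, and every subsequential limit of $Y$ has a density $v$.

The antisymmetry in Step 1 gives $E_H[W\sum_jZ_{x_0j}]=0$. In the limit, this says that
$$v(y)f(y')f(y-x')\,q_\Lambda(x',y')$$
is symmetric in $y,y'$ almost everywhere. The discontinuities of $f$ cause no difficulty, since all the limiting measures have densities. Taking $x'$ near $(y+y')/2$ gives $v(y)f(y')a(y')=v(y')f(y)a(y)$ for almost all $y,y'\in\Lambda\cap(-R,R)$. Hence $v=q_\Lambda(0,\cdot)$.

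By tightness, the values $y$ with $P_H(\pi(x_0)=y)<W^{-2}$ have total probability $o(1)$. For all other $y$, the set $H\cup\{x_0\to y\}$ is light. Add its sources to $\Sigma$ and iterate. ∎

Proposition 9 holds along every sequence. Its consequences are therefore uniform in the starting point, and uniform over all $H$ with
$$|H|\le W^{1/4},\qquad P(H\subset\pi)\ge e^{-\sqrt W}.\tag{6}$$

This allows us to reveal edges one at a time, because of the following observation.

**(T)** Let $I$ be an interval with $|I|\le W^4$. With probability $1-O(W^{-10})$, all edges with source in $I$ have length at most $W^2$, and every set of at most $W^{1/4}$ of these edges satisfies (6).

The first assertion follows from Lemma 7. The second is a union bound over $\exp(O(W^{1/4}\log W))$ possible sets.

## 5. Gates

In this section $n/W\to\infty$. Fix $K>2\delta+2$; constants may now depend on $K$. Let $t_g=gKW$. The *gates* are the sets $\Gamma_g=\mathbb Z\cap(t_g,t_g+\delta W]$ that are contained in $[n]$, indexed by $g=0,\dots,g_*$.

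Given $\pi$, independently *mark* each edge $i\to y$ that has both ends in one gate, with probability $f(\delta)/F(y-i)$. Let $G$ be the set of unmarked edges. In the joint weight of $\pi$ and its marks, every marked edge contributes the same factor $f(\delta)$. This gives the key property:

> Given $G$, the marked edges form independent uniform bijections, one in each gate, from the vacant sources to the vacant targets.

A *strand* is a path in $G$ from the target of a marked edge to the source of the next marked edge. It may consist of a single site. The strands are determined by $G$.

The limiting Markov chain of Proposition 9 can be marked by the same rule. The marking probability is almost everywhere continuous, so the marks converge jointly with the orbit. (If the limiting start is an endpoint of a gate, we ignore the mark on the first step.)

Far from the ends of $[n]$, the chain is the random walk with step density $f/\int f$, and the gates are $(gK,gK+\delta]$. After a marked step, the walk is uniform on the current gate. So the gates of successive marks form a symmetric random walk on $\mathbb Z$. Let $(\gamma_j)$ be its step law, and put
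$$\rho=\frac{\delta^2f(\delta)}{\int f},\qquad\lambda=\frac{KW}{\xi}.$$

**Lemma 10.** We have $\rho W\sum_{j\ge1}j^2\gamma_j=1/\lambda$. For each $\eta>0$ and all large $K$,
$$\sum_{j\ge2}j^2\gamma_j<\eta\sum_{j\ge1}j^2\gamma_j.\tag{7}$$

*Proof.* From any point, a mark occurs within a bounded number of steps with probability bounded below. Modulo $K$, the uniform law is stationary, and under it each step is marked with probability $\rho/K$. By the renewal theorem, the mean time between marks is $K/\rho$.

By Wald's identity, the displacement over $m$ such periods has second moment $m\sigma^2K/\rho$. This displacement differs by at most $\delta$ from $K$ times a sum of $m$ independent variables with law $\gamma$. Letting $m\to\infty$ gives $K^2\sum_{j\in\mathbb Z}j^2\gamma_j=\sigma^2K/\rho$. This is the first claim.

Start the walk uniformly in gate $0$. For $j\ge1$, let $A_j$ be the event that it enters $(jK,\infty)$ before its first mark. The entering step cannot be marked. By log-concavity, the overshoot is stochastically bounded by the absolute value of one step.

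The walk is recurrent. So, given $A_j$, it is marked in gate $j$ before leaving $(jK-K/2,jK+K/2)$ with probability at least $1-\varepsilon$, where $\varepsilon\to0$ as $K\to\infty$. Hence $\gamma_1\ge(1-\varepsilon)P(A_1)$ and $\gamma_j\le P(A_j)\le\varepsilon^{j-1}P(A_1)$. This proves (7). ∎

Fix $\eta\in(0,1/2)$ and $K$ satisfying (7). We use the following notation.

- $N_g$ is the number of strands from gate $g$ to gate $g+1$.
- For $h\le g$, $S(h,g)$ is the number of strands from gates $\le h$ to gates $>g$.
- A *traversal* of an interval $I$ is an unmarked path from the left of $I$ to its right, with all intermediate sites in $I$.
- A gate $g$ is *deep* if $W^{3/2}\le t_g\le n-W^{3/2}$.

**Lemma 11.** For large $W$ the following hold.

(a) If $|I|=rW$ with $1\le r\le W^2$, the expected number of traversals of $I$ is at most $CWe^{-c\sqrt r}+CW^{-7}$.

(b) For each $g<g_*$, with probability $1-O(W^{-10})$ we have $N_g\ge cW$, and also $N_g\ge(1-\eta)/\lambda$ if $g$ is deep.

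(c) Uniformly over deep $g$,
$$ES(g,g)\le\frac{1+o(1)}{\lambda},\qquad\sum_{1\le r\le W^{3/2}}ES(g-r,g)\le\frac\eta\lambda.$$

*Proof.* (a) Let $m=\lfloor\min(\sqrt r,W^{1/4})\rfloor$, and divide $I$ into $m+1$ nearly equal parts. A traversal either jumps over one part in a single step, or contains $m$ consecutive unmarked edges inside $I$. Distinct traversals share no edges. By Lemma 7, the expected number of the first kind is at most $(m+1)(CWe^{-c\sqrt r}+e^{-cW})$.

For the second kind, recall that $q_\Lambda\ge cf$ on $\Lambda^2$. So there is $m_0$ such that the limiting chain, from any start, is marked within $m_0$ steps with probability bounded below. Reveal the orbit of a site of $I$ in blocks of $m_0$ steps. By Proposition 9 and (T), its first $m$ edges are distinct, unmarked and inside $I$ with probability at most $Ce^{-cm}+O(W^{-10})$. Summing over the sites of $I$ proves (a).

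(b) Call $x\in\Gamma_g$ *successful* if its outgoing edge is marked, and the next marked edge on its orbit comes within $m$ steps and lies in gate $g+1$. There are at most $N_g$ successful sites.

For the limiting chain started uniformly in the gate, and for large fixed $m$, the success probability is at least a constant $\beta>0$. For deep gates, we can take $\beta$ arbitrarily close to $\rho\gamma_1/\delta$.

Sample $\lfloor W^{1/5}\rfloor$ independent uniform sites of $\Gamma_g$, and reveal the first $m+1$ edges of each orbit in turn, with their marks. While the revealed edges satisfy (6), Proposition 9 gives each trial conditional success probability at least $\beta-o(1)$. By Azuma's inequality and (T), the fraction of successes is below $\beta-\varepsilon$ with probability $O(W^{-10})$.

On the other hand, given any marked permutation with $N_g\le(\beta-2\varepsilon)|\Gamma_g|$, that fraction is below $\beta-\varepsilon$ with probability at least $1/2$. Hence
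$$P\big(N_g\le(\beta-2\varepsilon)|\Gamma_g|\big)=O(W^{-10}).$$
Lemma 10 gives $\rho\gamma_1W>(1-\eta)/\lambda$, so (b) follows.

(c) For fixed $j$ and gates $h$ within bounded distance of $g$, Proposition 9 shows that the expected number of strands from $h$ to $h+j$ is $(\rho\gamma_j+o(1))W$. By (a),
$$ES(h,h')\le CWe^{-c\sqrt{h'-h}}+CW^{-7}\qquad(0\le h'-h\le W^{3/2}).\tag{8}$$
So long strands are negligible, and for each fixed $r\ge0$,
$$W^{-1}ES(g-r,g)\to\rho\sum_j(j-r)_+\gamma_j.$$
By (8), this limit may be summed over $r$. Now use Lemma 10, with $j\le j^2$ and $\sum_{r\ge1}(j-r)_+=j(j-1)/2$ for $j\ge1$. ∎

## 6. The sweep: proof of Theorem 2

By passing to a subsequence, we may assume that $n/W$ converges in $[0,\infty]$. Suppose first that $n/W\to\infty$.

Fix $T>s_k$, with $T>\ell$ if $\ell<\infty$. Choose $\eta$ and $K$ as in Section 5. The *window* consists of the gates $g<g_*$ with
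$$x_1-W^{3/2}\le t_g\le x_1+T\xi.$$
It contains at most $T/\lambda+O(\sqrt W)$ gates. Let $\mathcal A$ be the event, determined by $G$, that the following hold:

- the bounds of Lemma 11(b) hold throughout the window;
- the tagged points lie on distinct strands;
- both ends of the strand of $x_i$ lie in gates with $|t_g-x_i|<W^{3/2}$.

By Lemma 11(b) and Proposition 9, applied to $\pi$ and $\pi^{-1}$, we have $P(\mathcal A)\to1$.

**Pieces.** Reveal $G$, and then reveal the marked edges gate by gate, from left to right. Just before gate $g$ is revealed, cut the known paths and cycles at the tagged points, and ignore cycles with no tagged point. Each resulting *piece* starts and ends at a tagged point or at a gate $\ge g$. The *link* $(i,j)$ *forms* when a piece from $x_i$ to $x_j$ first appears. It records that $\hat\pi(i)=j$.

Call a piece from gate $g$ to gate $g$ a loop. Let $d_g$ be the number of non-loop pieces that start at gate $g$. The same number end there. A non-loop piece starting at gate $g$ either ends at a tagged point or finishes with a strand counted by $S(g,g)$. Therefore
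$$N_g\le d_g\le S(g,g)+k.\tag{9}$$

Revealing gate $g$ joins each incoming non-loop piece, possibly through loops, to an outgoing non-loop piece. By symmetry, this bijection is uniform. So if the piece leaving $x_i$ ends at gate $g$, and the piece entering $x_j$ starts there, the link $(i,j)$ forms with conditional probability exactly $1/d_g$. Otherwise it cannot form at $g$. Two or more links form with probability at most $k^4/(d_g(d_g-1))$.

**Tagged pieces rarely skip a gate.** Call a gate in the window *ordinary* if $t_g$ is at distance at least $2W^{3/2}$ from $0$, from $n$, and from all tagged points. On $\mathcal A$, no link involving a point $x_i>t_g$ can form at an ordinary gate $g$.

Call an ordinary gate $g$ *regular* if, for each $x_i<t_g$, both pieces at $x_i$ have their other end at a tagged point or at gate $g$.

Suppose $\mathcal A$ holds, $x_i<t_g$, and the piece leaving $x_i$ ends at a gate beyond $g$. Then, at some gate $h<g$ of the window, it was joined to a piece running from $h$ to a gate beyond $g$. There were at most $S(h,g)$ such pieces, since they have distinct last strands. Given $G$, this event therefore has probability at most $\sum_hS(h,g)/N_h$.

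For deep $h$ we have $1/N_h\le2\lambda$, so these terms have total expectation at most $2\eta$ by Lemma 11(c). The other terms contribute $o(1)$ by (8). Pieces entering $x_i$ are handled in the same way, since by inversion symmetry the leftward strand counts have the same expectations. Thus, uniformly over ordinary $g$,
$$P(\mathcal A,\ g\text{ is not regular})\le4k\eta+o(1).\tag{10}$$

On $\mathcal A$, an ordinary gate has $\lambda d_g\ge1-\eta$, so $|\lambda d_g-1|\le\lambda d_g-1+2\eta$. By (9) and Lemma 11(c),
$$E\big[\,|1/d_g-\lambda|\,;\ \mathcal A\big]\le\lambda(4\eta+o(1)).\tag{11}$$

**Comparison with an ideal chain.** Call a pair $(i,j)$ *available* at gate $g$ if $i$ has no image yet, $j$ has no preimage yet, and $\max(x_i,x_j)<t_g$. At each gate, the ideal chain adds each available link with probability $\lambda$, these choices being mutually exclusive.

At a regular gate, the true process has the same available links. At any ordinary gate, on $\mathcal A$, it forms a link with probability at most $2k^2\lambda$. By (10) and (11), the expected total variation distance between the two transition laws at an ordinary gate, on $\mathcal A$, is at most $C_k\lambda(\eta+o(1))$. Here $C_k$ depends only on $k$. Each of the $O(\sqrt W)$ other gates of the window contributes $O(1/W)$. On $\mathcal A$, no link forms before the window.

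Coupling step by step, the two processes agree throughout the window with probability at least
$$1-C_kT\eta-o(1).$$

Use $(t_g-x_1)/\xi$ as time. Consecutive gates are then $\lambda$ apart, and $\lambda\to0$. So the ideal chain converges to the process in which each available pair $(i,j)$ is linked at rate one after time $\max(s_i,s_j)$. This is the construction of $\tau$, with link times $T_{i\tau(i)}$.

**Locations of the maxima.** Suppose $(i,j)$ forms at a gate $g$ of the window. The path from $x_i$ to $x_j$ passes through $\Gamma_g$, so $M_i\ge t_g$. All its marked edges lie in gates $\le g$, and on $\mathcal A$ its endpoints are less than $t_g+W^{3/2}$. If $M_i>t_g+3W^{3/2}$, the path therefore contains a traversal of $(t_g+W^{3/2},t_g+2W^{3/2}]$. By Lemma 11(a), with probability tending to one this happens for no gate of the window. So $M_i=t_g+o(\xi)$.

**The end of the sweep.** If $\ell=\infty$, the limit process forms all its links before time $T$ with probability tending to one as $T\to\infty$.

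If $\ell<\infty$, only the last gate $g_*$ remains after the window. The piece leaving each tagged point without an image now ends at a vacant source of that gate. Permuting these sources preserves the uniform law, so the remaining links form a uniform bijection. Their maxima are $n-O(W)$. By memorylessness, the links of $\tau$ formed after time $\ell$ also form a uniform bijection.

Letting $W\to\infty$, then $\eta\to0$, and then $T\to\infty$ proves the theorem when $n/W\to\infty$.

**Bounded $n/W$.** Here $\ell=0$, and we must show that $\hat\pi$ is asymptotically uniform. We use a single gate. By the last-gate argument, it suffices that the orbit of each tagged point meets a marked edge before it next meets a tagged point, with probability tending to one.

If $\lim n/W>0$, take $\delta$ below this limit and apply Proposition 9. If $n/W\to0$, take all of $[n]$ as the gate. Every edge is then marked with probability at least $f(\delta)$. Given boundedly many edges, a swap shows that any two available targets for the next edge have probabilities within a factor $f(\delta)^{-2}$ of each other. So each of the first boundedly many steps hits a tagged point with probability $O(1/n)$, which suffices. ∎

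## 7. Proof of Corollary 3

For $k=2$, the permutation $\tau$ is a transposition with probability $\frac12e^{-|s_1-s_2|}$. Theorem 2 holds along every sequence, so as $n,W\to\infty$,
$$P(y\in\mathcal C(x))=\tfrac12e^{-|x-y|/\xi}+o(1),\tag{12}$$
uniformly over $x\ne y$ with $|x-y|/\xi$ bounded.

**(a)** The upper bound follows from Theorem 1. When $\min(W,n)$ is large, summing (12) over $|y-x|\le\xi$ gives the lower bound. Otherwise it follows from $|\mathcal C(x)|\ge1$.

**(b), (c)** Kingman's continuity theorem [9, §2.3] states the following. If, for every $k$, the partition induced on $k$ uniform samples converges in law, then the ranked block frequencies converge in law to those of the limiting exchangeable partition.

By Theorem 2, the limiting partition is given by the cycles of $\tau$, with the $s_i$ independent and uniform on $[0,\ell]$. It depends only on $\ell$. For $\ell=0$, the permutation $\tau$ is uniform, which gives $\mathrm{PD}(1)$. Integrating (12) gives the formula in (c).

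**(d)** The first claim is Theorem 2 with $k=1$. For the second, write $E|\mathcal C(x)|^k$ as a sum over $k$-tuples of sites. Theorem 2 gives pointwise convergence after rescaling, and Theorem 1 supplies the dominating function $Ce^{-c\max|s_i|}$. Hence
$$\frac{E|\mathcal C(x)|^k}{\xi^k}\to m_k:=\int_{\mathbb R^k}P\big(\tau\text{ built from }0,s_1,\dots,s_k\text{ is one cycle}\big)\,ds.$$
The same domination gives $m_k\le C^{k+1}k!$, so these moments determine the limit law.

Order the $k+1$ points and integrate over the gaps between them. This produces a factor $(k+1)!$, and turns arrivals of new points into events of weight one per unit time.

When $h$ paths are open, there are $h^2$ available links. As in [5], $h$ of them close a cycle and $h(h-1)$ merge two paths. Each holding period at height $h$ integrates to $1/h^2$. A single cycle results exactly when only the final link closes a cycle.

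Let $A_h(z)$ be the total weight of such histories from height $h$ until the first visit to $h-1$, with $z$ marking arrivals. Then $A_1=\sum_km_kz^k/(k+1)!$. Decomposing at the first event gives
$$A_1=\frac1{1-zA_2},\qquad A_h=\frac{h(h-1)}{h^2-zA_{h+1}}\quad(h\ge2).$$
Dividing $A_h$ by $h-1$ for $h\ge2$ yields
$$A_1=\cfrac1{1-\cfrac z{2-\cfrac z{3-\cdots}}}.$$

The series $B_h=\sum_m(-z)^m/(m!(m+h)!)$ satisfy $B_{h-1}=hB_h-zB_{h+1}$. Hence $A_1=B_1/B_0$. Since $B_0'=-B_1$ and $(zB_1)'=B_0$,
$$\sum_{k\ge0}m_k\frac{z^k}{k!}=(zA_1)'=1+z\,\frac{B_1^2}{B_0^2}.$$
Finally, $B_0=J_0(2\sqrt z)$ and $\sqrt z\,B_1=J_1(2\sqrt z)$. ∎
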